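\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cpstar}{CP$^*$}
\newcommand{\Peb}{\mathrm{Peb}}
\newcommand{\pred}{\mathrm{pred}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\up}{\mathrm{up}}
\newcommand{\down}{\mathrm{down}}
\newcommand{\Search}{\mathsf{Search}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\sel}[2]{\llbracket #1\neq #2\rrbracket}
\newcommand{\form}[1]{\langle #1\rangle}

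\title{Dag-like Lifting with Comparison Gadgets and\\ Exponential Separations in Circuit and Proof Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a theorem that lifts black pebbling price to the size of dag-like communication protocols, using a gadget that compares two long integers. In contrast to the usual dag-like lifting theorems, the lifted problem stays easy for cutting planes. This answers two questions of de Rezende, Meir, Nordström, Pitassi, Robere, and Vinyals (2020):
\begin{itemize}
\item Cutting planes with unbounded coefficients is exponentially stronger than cutting planes with polynomially bounded coefficients. We construct constant-width CNF formulas with $N$ clauses that have refutations of length $O(N)$ in the first system and require length $2^{\Omega(N^{1/20})}$ in the second. The earlier separation applied only to refutations of small space, and the question for length goes back to Buss and Clote (1996).
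\item There is a polynomial-time computable function of $N$ variables that has monotone real circuits of size $O(N)$ and requires monotone Boolean circuits of size $2^{\Omega(N^{1/20})}$. An explicit separation was previously known for formulas only.
\end{itemize}
The bound on coefficients is tight up to a constant factor in the number of bits: for a parameter $n$, the linear-length refutations use $O(n)$-bit coefficients, while with $\varepsilon n$ bits the length must be $2^{\Omega(n)}$.
\end{abstract}

\section{Introduction}

A \emph{lifting theorem} turns a lower bound for a simple combinatorial model into a lower bound for communication protocols, by hiding each piece of the input inside a two-party gadget. Raz and McKenzie~\cite{RM99} proved such a theorem for ordinary protocols, which correspond to monotone formulas. Garg, Göös, Kamath, and Sokolov~\cite{GGKS20} proved one for dag-like protocols, which correspond to monotone circuits and give length lower bounds for cutting planes. Their theorem has since been simplified and sharpened in several ways~\cite{GKMP20,LMMPZ22,dRV25}.

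These dag-like theorems are robust: the lifted formula is hard for cutting planes whatever the size of the coefficients. For this very reason they cannot show that large coefficients help. De Rezende et al.~\cite{dRMNPRV20} found a way to tell large coefficients from small ones, by lifting Nullstellensatz degree with the equality gadget. Their theorem concerns ordinary protocols, so it yields bounds on small-space proofs and on formulas. They asked for the corresponding separations for unrestricted proofs and for circuits. We prove both.

\subsection{A Dag-like Lifting Theorem}

Let $G$ be a directed acyclic graph (DAG) on $n$ vertices. Throughout the paper, DAGs have indegree at most $2$ and a single sink. At each vertex $v$ we place the following gadget. Alice holds an $n$-bit integer $a_v$ and a pointer $\pi_v$, Bob holds a table of $n$-bit integers, and $b_v$ is the table entry selected by $\pi_v$. In Section~\ref{sec:formula} we define a $15$-CNF formula $F_G$ with $O(n^{20})$ clauses. By constraints on individual digits, it asserts that $a_v\le b_v$ everywhere, that strict inequality propagates from the predecessors of a vertex to the vertex itself, and that the inequality is not strict at the sink.

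We determine the complexity of finding a falsified clause of $F_G$ by a \emph{rectangle-dag}, the standard model of dag-like communication, in terms of the black pebbling price $\Peb(G)$.

\begin{theorem}\label{th:lifting-intro}
For every large enough $n$ and every $n$-vertex DAG $G$ with $\Peb(G)\ge 4$, the smallest rectangle-dag for $\Search(F_G)$ has size $n^{\Theta(\Peb(G))}$.
\end{theorem}

On the other hand, we show that $F_G$ has a cutting planes refutation of linear length for every $G$. Theorem~\ref{th:lifting-intro} is about a particular family of search problems, and it does not subsume the Nullstellensatz lifting theorem of~\cite{dRMNPRV20}. What it strengthens are the two separations for which that theorem was used.

\subsection{A Length Separation in Proof Complexity}

The cutting planes system CP~\cite{CCT87} refutes a CNF formula by reasoning with integer linear inequalities. Its subsystem \cpstar{} admits only coefficients of polynomial magnitude. Exponential lower bounds were proved first for \cpstar{}~\cite{BPR97,Kra97} and then for CP~\cite{Pud97}. Buss and Clote~\cite{BC96} showed that coefficients with polynomially many bits always suffice, and left open whether \cpstar{} polynomially simulates CP.

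Earlier results on this question involve space. Galesi, Pudlák, and Thapen~\cite{GPT15} showed that CP refutes every unsatisfiable formula in constant line space, and that constant-size coefficients do not suffice for this. The closest result is that of de Rezende et al.~\cite{dRMNPRV20}. They gave formulas of size $N$ with CP refutations of length $\tilde O(N^2)$ and constant line space, for which every \cpstar{} refutation of length $L$ and line space $s$ has $s\log L=\tilde\Omega(N)$. This does not exclude short \cpstar{} refutations of large space. To our knowledge no superpolynomial separation in length was known; see~\cite{FGI26} for the relations among these and nearby systems. Our main result is such a separation.

\begin{theorem}\label{th:cp-intro}
There is an explicit family of $15$-CNF formulas with $N$ clauses that have CP refutations of length $O(N)$, while every \cpstar{} refutation has length $2^{\Omega(N^{1/20})}$.
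\end{theorem}

The lower bound makes no assumption on space. It holds even if every sound two-premise inference is allowed, and even for coefficients of magnitude $2^{\varepsilon N^{1/20}}$. The upper bound uses only the usual syntactic rules. Unlike the refutations in~\cite{dRMNPRV20}, ours do not have constant space.

\subsection{An Explicit Separation in Circuit Complexity}

A monotone real circuit~\cite{Pud97} computes a Boolean function using arbitrary non-decreasing real functions of two arguments as gates. The classical lower bound methods for monotone Boolean circuits extend to this model~\cite{Pud97,HC99,Juk99}. Rosenbloom~\cite{Ros97} showed that real gates are nevertheless exponentially more powerful. His proof counts slice functions and so does not exhibit a hard function; see also the survey~\cite{dRGR22}. De Rezende et al.~\cite{dRMNPRV20} obtained an explicit separation between real and Boolean monotone \emph{formulas}, and asked for one between circuits.

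\begin{theorem}\label{th:circuit-intro}
There is a polynomial-time computable family of monotone Boolean functions on $N$ variables that have monotone real circuits of size $O(N)$, while every monotone Boolean circuit for them has size $2^{\Omega(N^{1/20})}$.
\end{theorem}

\subsection{Overview of Techniques}

\paragraph{The formula.}
Suppose that $a_v\le b_v$ is known. Then the statement ``some digit is $0$ in $a_v$ and $1$ in $b_v$'' is equivalent to $b_v-a_v\ge1$. The first form is a wide disjunction that can be propagated through $G$ by small clauses. The second is a single inequality with large coefficients. The formula $F_G$ is designed so that CP can derive $a_v\le b_v$ and then move freely between the two forms. In~\cite{dRMNPRV20} large coefficients pack a conjunction of equalities; here they pack a disjunction.

Pebbling formulas with disjunctions at the vertices appear in~\cite{BIW04}. Naming the true disjunct by a pointer is familiar from the stone formulas~\cite{AJPU07} and the coloured local search principle~\cite{KST07}. A pointer that selects a whole block of bits is the column-index gadget of~\cite{GKMP20}. What we add is Alice's integer, and the rules that force $a_v\le b_v$.

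\paragraph{Lifting theorem.}
An adversary walks from the root of the rectangle-dag towards the leaves, holding an input in the current rectangle. Each rectangle determines few pointers, and the adversary treats a vertex with a determined pointer as pebbled if $a_v<b_v$ and as unpebbled if $a_v=b_v$. Its moves form a pebbling with few pebbles, so it never pebbles the sink and never reaches a leaf.

The framework is that of~\cite{GGKS20}. We discard a few inputs of each player, working upwards from the leaves, and we use a density-restoring partition in the style of~\cite{GLMWZ16,GPW20}. As in~\cite{LMMPZ22}, newly determined pointers are handled by a statement about spread set systems, related to~\cite{ALWZ21}.

The new step lets the adversary \emph{change its mind}. It may have set $a_v=b_v$ and later need $a_v<b_v$, while staying in the same rectangle. Fix all of Bob's input except $b_v$. Among the values of $b_v$ that Bob's side of the rectangle allows, only one is the largest. So after discarding a tiny fraction of his inputs, we can always increase $b_v$. This pruning resembles the thickness condition of~\cite{RM99}. It works because Bob's side of a rectangle does not depend on Alice's input, and it fails for the halfspace $a_v\ge b_v$. That halfspace is exactly what the short CP refutation uses.

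\paragraph{The separations.}
Both \cpstar{} refutations and monotone Boolean circuits give rectangle-dags, so both lower bounds follow from Theorem~\ref{th:lifting-intro}. The monotone real circuit comes from the CP refutation by Pudlák's interpolation method~\cite{Pud97}.

\subsection{Organization of This Paper}

Section~\ref{sec:prelim} fixes definitions. Section~\ref{sec:lifting} defines $F_G$ and proves the lower bound on rectangle-dags. The separations for cutting planes and for monotone circuits are in Sections~\ref{sec:cp} and~\ref{sec:circuits}, and Section~\ref{sec:conclusion} lists open problems. Appendix~\ref{app:upper} proves the upper bound in Theorem~\ref{th:lifting-intro}, which the separations do not need.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and $[n]=\{1,\dots,n\}$. We identify a string in $\{0,1\}^n$ with the integer it represents, digit $1$ being the most significant. The \emph{density} of a subset of a finite set is the fraction of the set that it contains.

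\subsection{Search Problems and Rectangle-Dags}

Let $F$ be an unsatisfiable CNF formula whose variables are divided between Alice and Bob, and let $\cX$ and $\cY$ be sets of assignments to their respective variables. In the problem $\Search(F)$ the input is $(x,y)\in\cX\times\cY$ and the task is to name a clause that it falsifies. The following model is due to Razborov~\cite{Raz95}, in the simplified form of~\cite{Pud10,Sok17}.

\begin{definition}
A \emph{rectangle-dag} of size $s$ for $\Search(F)$ is a sequence of rectangles $A_t\times B_t\subseteq\cX\times\cY$, indexed by \emph{nodes} $t\in[s]$, such that $A_s\times B_s=\cX\times\cY$ and each node $t$ is of one of two kinds.
\begin{itemize}
\item A \emph{leaf} is labelled with a clause of $F$ that is falsified by every pair in $A_t\times B_t$.
\item An \emph{inner node} has two \emph{children} $t',t''<t$, possibly equal, such that $A_t\times B_t\subseteq(A_{t'}\times B_{t'})\cup(A_{t''}\times B_{t''})$.
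\end{itemize}
\end{definition}

\subsection{Cutting Planes}

A \emph{form} is an affine expression with integer coefficients. For a clause $C$, let $\form{C}$ be the sum of its literals, where $\neg q$ is read as $1-q$. A \emph{CP refutation} of $F$ is a sequence of inequalities ending in $0\ge1$, in which each line is
\begin{itemize}
\item an axiom $\form{C}\ge1$ with $C\in F$, or a Boolean axiom $q\ge0$ or $-q\ge-1$;
\item a linear combination of two earlier lines with non-negative integer multipliers; or
\item an inequality $\sum_i c_iq_i\ge\lceil c/d\rceil$, where $\sum_i dc_iq_i\ge c$ is an earlier line, the $c_i$ are integers, and $d$ is a positive integer.
\end{itemize}
Its \emph{length} is the number of lines. In a \emph{semantic} refutation a line may be any integer inequality that follows from two earlier lines over $\{0,1\}$-assignments. In \cpstar{} the coefficients are bounded in magnitude by a fixed polynomial in the number of variables and the length.

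The next lemma is standard~\cite{BPR97,Kra97}. We include the proof to make the dependence on the coefficients explicit.

\begin{lemma}\label{lem:cp-to-dag}
If a formula $F$ on $\nu$ variables has a semantic refutation of length $L$ with coefficients of magnitude at most $W$, then $\Search(F)$ has a rectangle-dag of size at most $2L(2\nu W+1)^3$.
\end{lemma}

\begin{proof}
Write line $\lambda$ as $\alpha_\lambda(x)+\beta_\lambda(y)\ge c_\lambda$, with $\alpha_\lambda$ and $\beta_\lambda$ homogeneous. For each integer $u$ with $|u|\le\nu W$, create a node $(\lambda,u)$ with rectangle $\{x:\alpha_\lambda(x)=u\}\times\{y:\beta_\lambda(y)<c_\lambda-u\}$. Every pair in it falsifies $\lambda$, and the last line with $u=0$ gives the whole domain. If $\lambda$ is an axiom the node is a leaf; for a Boolean axiom the rectangle is empty and any label will do.

If $\lambda$ follows from $\lambda_1$ and $\lambda_2$, use a binary tree rooted at $(\lambda,u)$ to split Alice's side according to $(u_1,u_2)=(\alpha_{\lambda_1}(x),\alpha_{\lambda_2}(x))$. This tree has fewer than $2(2\nu W+1)^2$ nodes. By soundness, the rectangle for $(u_1,u_2)$ is covered by those of $(\lambda_1,u_1)$ and $(\lambda_2,u_2)$, which we make its children.
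\end{proof}

\subsection{Black Pebbling}

Let $G$ be a DAG with vertex set $V$ and sink $z$, and let $\pred(v)$ be the set of predecessors of $v$. The \emph{black pebble game} starts from the empty set of pebbled vertices. A move either removes a pebble, or places a pebble on a vertex $v$ such that all of $\pred(v)$ is pebbled. The \emph{pebbling price} $\Peb(G)$ is the least $p$ such that $z$ can be pebbled with at most $p$ pebbles on the graph at any time. We use two classical results.

\begin{theorem}[\cite{HPV77}]\label{th:hpv}
Every $n$-vertex DAG $G$ has $\Peb(G)=O(n/\log n)$.
\end{theorem}

\begin{theorem}[\cite{PTC77}, with the superconcentrators of~\cite{GG81}]\label{th:ptc}
For infinitely many $n$ there is an $n$-vertex DAG $G_n$, constructible in time polynomial in $n$, with $\Peb(G_n)=\Omega(n/\log n)$.
\end{theorem}

\section{Lifting Pebbling Price to Dag Size}\label{sec:lifting}

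The goal of this section is the following form of the lower bound.

\begin{theorem}\label{th:lifting}
Let $G$ be an $n$-vertex DAG, and let $m$ be an integer with $1\le m\le n/(16\log n)$ and $3m<\Peb(G)$. Then every rectangle-dag for $\Search(F_G)$ has size at least $n^{m/4}/4$.
\end{theorem}

The lower bound in Theorem~\ref{th:lifting-intro} follows by taking the largest admissible $m$, which is $\Omega(\Peb(G))$ by Theorem~\ref{th:hpv}. We first define $F_G$, then state two lemmas and deduce Theorem~\ref{th:lifting} from them, and finally prove the lemmas.

\subsection{The Lifted Formula}\label{sec:formula}

\paragraph{Rules.}
Suppose that each vertex $v$ carries two strings $a_v,b_v\in\{0,1\}^n$. We write $\up(v,k)$ for the statement $(a_{v,k},b_{v,k})=(0,1)$, and $\down(v,k)$ for the statement $(a_{v,k},b_{v,k})=(1,0)$. A \emph{rule} $r$ has a set of \emph{premises}, a \emph{target} vertex, and a \emph{bound} $T_r$. There are three kinds.
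\begin{center}
\begin{tabular}{lllcc}
kind & one for each & premises & target & bound\\ \hline
order rule & $v\in V$, $j\in[n]$ & $\down(v,j)$ & $v$ & $j-1$\\
step rule & $v\in V$, $\kappa\colon\pred(v)\to[n]$ & $\up(u,\kappa(u))$ for $u\in\pred(v)$ & $v$ & $n$\\
sink rule & $j\in[n]$ & $\up(z,j)$ & $z$ & $0$
\end{tabular}
\end{center}
Each rule $r$ carries a \emph{witness} $k_r\in[n]$. A rule $r$ with target $v$ is \emph{satisfied} if one of its premises is false, or if $k_r\le T_r$ and $\up(v,k_r)$ holds.

The rules cannot all be satisfied. The order rules force $a_v\le b_v$ for all $v$. The step rules force every vertex to have an up digit, by induction in topological order. The sink rules forbid an up digit at $z$.

The \emph{support} $\supp(r)$ consists of the target and the vertices in the premises, so $|\supp(r)|\le3$. A rule \emph{inspects} digit $k$ of $v$ if $\up(v,k)$ or $\down(v,k)$ is one of its premises. Each rule inspects at most one digit of each vertex.

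\paragraph{Inputs.}
Let $R=n^4$. The vertices and the rules together form the set $\cM$ of \emph{registers}; note that $|\cM|\le2n^3$ for $n\ge2$. Put $\Sigma_v=\{0,1\}^n$ for a vertex $v$, and $\Sigma_r=[n]$ for a rule $r$.
\begin{itemize}
\item Alice holds $x_v=(\pi_v,a_v)\in\Omega_v=[R]\times\{0,1\}^n$ for each vertex, and $x_r=\pi_r\in\Omega_r=[R]$ for each rule. Her domain is $\cX=\prod_{i\in\cM}\Omega_i$. For $J\subseteq\cM$ we write $\Omega_J=\prod_{i\in J}\Omega_i$.
\item Bob holds a value $y_{i,p}\in\Sigma_i$ for each \emph{cell} $(i,p)\in\cM\times[R]$. His domain $\cY$ is the set of all such tables.
\end{itemize}
A pair $(x,y)$ determines $b_v=y_{v,\pi_v}$ and $k_r=y_{r,\pi_r}$.

\paragraph{Clauses.}
The digits $a_{v,k}$ and $y_{v,p,k}$ are Boolean variables. Each pointer $\pi_i$ and each value $y_{r,p}$ is encoded by a \emph{selector}. A selector $q$ with range $[K]$ has Boolean variables $q_1,\dots,q_{K-1}$, and the value $j$ is encoded by setting $q_h=1$ exactly for $h\ge j$. Let $\sel{q}{j}$ be the clause $q_{j-1}\vee\neg q_j$, with the nonexistent variables $q_0$ and $q_K$ left out. An encoding falsifies this clause exactly when its value is $j$. The sum of the corresponding forms telescopes:
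\begin{equation}\label{eq:telescope}
\sum_{j\in[K]}\form{\sel{q}{j}}=K-1 .
\end{equation}

For a rule $r$ and a tuple $\mathbf p=(p_u)_{u\in\supp(r)}$ of elements of $[R]$, let $C_{r,\mathbf p}$ be the disjunction of
\begin{itemize}
\item $\sel{\pi_u}{p_u}$ for each $u\in\supp(r)$,
\item $a_{u,j}\vee\neg y_{u,p_u,j}$ for each premise $\up(u,j)$, and
\item $\neg a_{u,j}\vee y_{u,p_u,j}$ for each premise $\down(u,j)$.
\end{itemize}
For each rule $r$ with target $v$, each $\mathbf p$, each $p'\in[R]$ and each $k\in[n]$, put
\[
C=C_{r,\mathbf p}\vee\sel{\pi_r}{p'}\vee\sel{y_{r,p'}}{k}.
\]
If $k>T_r$, the formula $F_G$ contains $C$. If $k\le T_r$, it contains $C\vee\neg a_{v,k}$ and $C\vee y_{v,p_v,k}$. It has no other clauses.

Thus $F_G$ has width at most $15$, it has $O(n^8)$ variables, and its number of clauses $N$ satisfies $n^{11}\le N=O(n^{20})$. The lower estimate comes from the order rules alone. We identify $\cX$ and $\cY$ with their encodings. If $(x,y)$ falsifies one of the clauses displayed for $r$, then $\pi_r=p'$ and $r$ is not satisfied. That $F_G$ is unsatisfiable, also by assignments that are not encodings, follows from Theorem~\ref{th:upper} below.

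\subsection{Proof of Theorem~\ref{th:lifting}}

The hypothesis on $m$ gives $n>100$ and $n^{16m}\le2^n$. Put $\theta=n^{1/4}$, so that $\theta>2$. A set $I\subseteq\cM$ is \emph{closed} if $\supp(r)\subseteq I$ for every rule $r\in I$. Unions of closed sets are closed, and every set $J$ lies in a closed set of size at most $4|J|$.

\begin{lemma}[Partition Lemma]\label{lem:partition}
Every $X\subseteq\cX$ can be partitioned into a \emph{leftover} of density less than $\theta^{-m}$ in $\cX$ and nonempty \emph{parts}. Each part $P$ has a closed \emph{core} $I$ with $|I|\le m$, such that all elements of $P$ agree on $I$ and
\begin{equation}\label{eq:dense}
\Pr_{x\in P}[x_J=\gamma]\le\frac{n^{|J|}}{|\Omega_J|}\qquad\text{for all }J\subseteq\cM\setminus I\text{ and }\gamma\in\Omega_J .
\end{equation}
If $X$ has density at least $1/2$, then $X$ itself is the only part, and its core is empty.
\end{lemma}

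\begin{lemma}[Hitting Lemma]\label{lem:hitting}
Consider finitely many cells $c$, each with a finite alphabet $\Sigma_c$. Let $\rho$ be a random partial assignment to at most $d$ cells, and suppose that every partial assignment $\tau$ satisfies
\[
\Pr[\tau\subseteq\rho]\le\prod_{c\in\dom\tau}\frac{\eta}{|\Sigma_c|}.
\]
Let $h$ be a positive integer with $h\eta d\le1/2$. Then a uniformly random total assignment extends some possible value of $\rho$ with probability at least $1-e^{-h/2}$.
\end{lemma}

Suppose, for contradiction, that $(A_t\times B_t)_{t\in[s]}$ is a rectangle-dag for $\Search(F_G)$ with $s<\theta^m/4$.

\paragraph{Discarding inputs.}
We define sets $\cX_0\supseteq\dots\supseteq\cX_s$ and $\cY_0\supseteq\dots\supseteq\cY_s$. Let $\cX_0$ consist of those $x$ in which every $a_v$ has more than $2m$ zeros, and let $\cY_0=\cY$.

For Alice, apply the Partition Lemma to $A_t\cap\cX_{t-1}$, and let $\cX_t$ be $\cX_{t-1}$ without the leftover. Each $x\in A_t\cap\cX_t$ then lies in a part $P_t(x)\subseteq A_t\cap\cX_{t-1}$, whose core we call $I_t(x)$.

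For Bob we need one more notion. Let $c\in V\times[R]$ be a cell and let $\Phi\subseteq[n]$. We call $y'$ a \emph{$(c,\Phi)$-increase} of $y$ if $y'_c>y_c$, and $y'$ agrees with $y$ on all other cells and on the digits $\Phi$ of the cell $c$. Define $Y_t^0\supseteq Y_t^1\supseteq\dots\supseteq Y_t^{m+1}$ as follows.
\begin{itemize}
\item $Y_t^0=B_t\cap\cY_{t-1}$.
\item $Y_t^1$ consists of those $y\in Y_t^0$ such that, for every set $U$ of at most $m$ cells,
\begin{equation}\label{eq:slice}
\Pr_{y'\in\cY}\bigl[\,y'\in Y_t^0\bigm| y'_U=y_U\,\bigr]\ge2^{-n}.
\end{equation}
\item For $j\in[m]$, the set $Y_t^{j+1}$ consists of those $y\in Y_t^j$ that have a $(c,\Phi)$-increase in $Y_t^j$ for every $c\in V\times[R]$ and every $\Phi$ with $|\Phi|\le m$.
\end{itemize}
Let $\cY_t=\cY_{t-1}\setminus(Y_t^0\setminus Y_t^{m+1})$, so that $B_t\cap\cY_t=Y_t^{m+1}$.

\begin{claim}\label{cl:large}
$\cX_s$ has density at least $1/2$, and $\cY_s$ is nonempty.
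\end{claim}

\begin{proof}
The complement of $\cX_0$ has density at most $n(n+1)^{2m}2^{-n}\le1/4$. The leftovers have total density at most $s\theta^{-m}<1/4$.

There are at most $2n^7$ cells, and hence at most $n^{8m}$ sets $U$. For each of them, the elements of $Y_t^0$ that violate~\eqref{eq:slice} have density less than $2^{-n}$ in $\cY$. So $Y_t^0\setminus Y_t^1$ has density at most $n^{8m}2^{-n}$.

Next fix $j$, $c$ and $\Phi$. Divide $\cY$ into classes by fixing all other cells and the digits $\Phi$ of $c$. Each class has at least $2^{n-m}$ elements. At most one element of $Y_t^j$ in each class has no $(c,\Phi)$-increase in $Y_t^j$, namely the one with the largest value in $c$. Summing over $j$, $c$ and $\Phi$, the density of $Y_t^1\setminus Y_t^{m+1}$ is at most $m\cdot nR\cdot(n+1)^m2^{m-n}\le n^{8m}2^{-n}$.

Altogether Bob loses density at most $2sn^{8m}2^{-n}\le2sn^{-8m}<1$.
\end{proof}

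\paragraph{The invariant.}
Call $S\subseteq V$ \emph{reachable} if some play of the pebble game arrives at $S$ without ever using more than $3m$ pebbles. Subsets of reachable sets are reachable. Since $3m<\Peb(G)$, no reachable set contains $z$.

\begin{definition}
Let $I$ be closed. A pair $(x,y)$ is \emph{safe on $I$} if
\begin{enumerate}
\item[(S1)] $a_v\le b_v$ for every vertex $v\in I$;
\item[(S2)] every rule in $I$ is satisfied; and
\item[(S3)] the \emph{pebbled set} $S=\{v\in I\cap V:a_v<b_v\}$ is reachable.
\end{enumerate}
It is \emph{saturated} if, in addition, $S$ contains every vertex $v\in I$ with $\pred(v)\subseteq S$. A node $t$ is \emph{live} if there are $x\in A_t\cap\cX_t$ and $y\in B_t\cap\cY_t$ such that $(x,y)$ is safe on $I_t(x)$.
\end{definition}

A pair that is safe on $I$ is safe on every closed subset of $I$. We show that the root is live, that no leaf is live, and that every live inner node has a live child. Since children have smaller indices, this is a contradiction.

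\begin{claim}
The root $s$ is live, and no leaf is live.
\end{claim}

\begin{proof}
The set $A_s\cap\cX_{s-1}=\cX_{s-1}$ has density at least $1/2$, so $I_s(x)=\emptyset$ for all $x\in\cX_s$. Every pair is safe on $\emptyset$, and $\cX_s\times\cY_s$ is nonempty. Hence the root is live.

Suppose that $(x,y)$ shows a leaf $t$ to be live, and let the label of $t$ be a clause of the rule $r$. Then $(x,y)$ does not satisfy $r$. For every $x'\in P_t(x)$ the pair $(x',y)$ also falsifies the label, so $\pi_r$ is constant on $P_t(x)$. As $n/R<1$, inequality~\eqref{eq:dense} forces $r\in I_t(x)$. This contradicts (S2).
\end{proof}

Now let $t$ be a live inner node, as shown by $(x,y)$, and write $I=I_t(x)$ and $P=P_t(x)$. The adversary first changes its mind about some of the vertices in $I$.

\begin{claim}\label{cl:saturate}
There is $\hat y\in Y_t^1$ such that $(x,\hat y)$ is safe on $I$ and saturated.
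\end{claim}

\begin{proof}
We start with $y\in Y_t^{m+1}$. Suppose that the current pair is safe on $I$, that Bob's input lies in $Y_t^{j+1}$ with $j\ge1$, and that some vertex $v\in I\setminus S$ has $\pred(v)\subseteq S$. By (S1) we have $a_v=b_v$. Let $\Phi$ be the set of digits of $v$ that are inspected by rules in $I$, so that $|\Phi|\le m$. Replace Bob's input by a $((v,\pi_v),\Phi)$-increase in $Y_t^j$. This changes only $b_v$, and afterwards $a_v<b_v$.

Condition (S1) still holds. The pebbled set becomes $S\cup\{v\}$, which has size at most $m$ and is reached from $S$ by a legal move, so (S3) holds. For (S2), consider a rule $r\in I$. No digit inspected by $r$ has changed, and neither has $k_r$. If the premises of $r$ hold now, then they held before. In that case $k_r\le T_r$, and the target of $r$ had an up digit at $k_r$. The target is therefore not $v$, and $r$ is still satisfied.

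Each such step adds a vertex of $I$ to $S$. So after at most $m$ steps the pair is saturated, and Bob's input is still in $Y_t^1$.
\end{proof}

From now on $S$ denotes the pebbled set of $(x,\hat y)$. Let $U=\{(i,\pi_i):i\in I\}$ be the set of cells that $x$ points to in $I$. Every $x'\in P$ points to the same cells in $I$.

\paragraph{Demands.}
Let $x'\in P$, with entries $\pi'_i$ and $a'_v$. For each child $t'$ of $t$ we have $x'\in\cX_{t-1}\subseteq\cX_{t'}$, so $I_{t'}(x')$ is defined whenever $x'\in A_{t'}$. Let $J(x')$ be the union of these at most two cores, with $I$ removed. Then $|J(x')|\le2m$, and $I\cup J(x')$ is closed.

We define the \emph{demand} $\rho(x')$, a partial assignment to the cells $(i,\pi'_i)$ with $i\in J(x')$. It treats the vertices first and then the rules.
\begin{itemize}
\item For a vertex $v\in J(x')$ with $\pred(v)\not\subseteq S$, the value is $a'_v$.
\item For a vertex $v\in J(x')$ with $\pred(v)\subseteq S$, the value is $a'_v$ with one zero changed to a one. We use the first zero digit of $v$ that no rule in $J(x')$ inspects. It exists because $x'\in\cX_0$.
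\item Let $r\in J(x')$ be a rule with target $v$. Then $v\in I\cup J(x')$, so Bob's string at $v$ has been determined, either by $\hat y_U$ or by the two cases above. The value for $r$ is the first digit at which this string differs from $a'_v$, or $1$ if they are equal.
\end{itemize}

\begin{claim}\label{cl:safe}
If $x'\in P$, and $y'\in\cY$ extends $\rho(x')$ and agrees with $\hat y$ on $U$, then $(x',y')$ is safe on $I\cup J(x')$.
\end{claim}

\begin{proof}
Write $J=J(x')$. On the registers in $I$, the strings and witnesses of $(x',y')$ are those of $(x,\hat y)$. So (S1) holds on $I$, and it holds on $J$ by construction. The new pebbled set is
\[
S'=S\cup\{v\in J\cap V:\pred(v)\subseteq S\}.
\]
It has at most $3m$ elements and is reached from $S$ by legal placements, which gives (S3). By saturation, $S'$ contains every vertex $v\in I\cup J$ with $\pred(v)\subseteq S$.

The rules in $I$ remain satisfied because $I$ is closed. Let $r\in J$ be a rule with target $v$ whose premises all hold. For a vertex in $J$, the two strings agree at every digit inspected by a rule in $J$. So each vertex in a premise of $r$ lies in $I$. Its two strings differ, and hence it lies in $S$.

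It follows that $r$ is not a sink rule, since $z\notin S$. If $r$ is a step rule, then $\pred(v)\subseteq S$ and so $v\in S'$. The witness $k_r$ is the first digit at which the strings of $v$ differ. Bob's string is the larger, so $\up(v,k_r)$ holds and $r$ is satisfied. If $r$ is the order rule with premise $\down(v,j)$, then $v\in S$, and again $k_r$ is the first differing digit and $\up(v,k_r)$ holds. The strings differ at $j$ in the opposite direction, so $k_r<j$ and $r$ is satisfied.
\end{proof}

\begin{claim}\label{cl:match}
There are $x'\in P$ and $y'\in Y_t^0$ such that $y'$ extends $\rho(x')$ and agrees with $\hat y$ on $U$.
\end{claim}

\begin{proof}
Choose $x'\in P$ uniformly. The demand $\rho(x')$ assigns at most $2m$ cells, all outside $U$. Let $\tau$ be a partial assignment that is contained in some demand. Its cells belong to distinct registers outside $I$.

Suppose that $\tau\subseteq\rho(x')$. If $\tau$ assigns a cell $(r,p)$ of a rule, then $x'_r=p$. If $\tau$ assigns $\sigma$ to a cell $(v,p)$ of a vertex, then $\pi'_v=p$ and $a'_v$ is within Hamming distance $1$ of $\sigma$, which leaves at most $n+1$ choices for $x'_v$. By~\eqref{eq:dense}, $\Pr[\tau\subseteq\rho(x')]$ is at most a product with a factor $n(n+1)/(R2^n)$ for each vertex cell and a factor $n/R$ for each rule cell. The factor for register $i$ is at most $\eta/|\Sigma_i|$, where $\eta=n(n+1)/R\le2/n^2$.

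Apply the Hitting Lemma to the cells outside $U$, with $d=2m$ and $h=2n$. We have $h\eta d\le8m/n\le1/2$. So a uniformly random $y'$ with $y'_U=\hat y_U$ fails to extend any demand with probability at most $e^{-n}<2^{-n}$. Since $\hat y\in Y_t^1$, inequality~\eqref{eq:slice} says that $y'\in Y_t^0$ with probability at least $2^{-n}$. Hence some $y'\in Y_t^0$ with $y'_U=\hat y_U$ extends a demand.
\end{proof}

Take $(x',y')$ from Claim~\ref{cl:match}. It lies in $A_t\times B_t$, and so in $A_{t'}\times B_{t'}$ for a child $t'$. Moreover $x'\in\cX_{t-1}\subseteq\cX_{t'}$ and $y'\in\cY_{t-1}\subseteq\cY_{t'}$. The core $I_{t'}(x')$ is a closed subset of $I\cup J(x')$, so by Claim~\ref{cl:safe} the pair is safe on it. Thus $t'$ is live, and Theorem~\ref{th:lifting} follows.\qed

\subsection{Proof of Lemma~\ref{lem:partition}}

For $X\subseteq\cX$, $I\subseteq\cM$ and $\alpha\in\Omega_I$, let
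\[
\mu(I,\alpha)=\Pr_{x\in\cX}[\,x\in X\mid x_I=\alpha\,].
\]
As long as $X$ has density at least $\theta^{-m}$, choose a closed set $I$ and an $\alpha\in\Omega_I$ that maximize $\theta^{-|I|}\mu(I,\alpha)$. Make $P=\{x\in X:x_I=\alpha\}$ a part with core $I$, remove it from $X$, and repeat. What remains at the end is the leftover.

Comparing with the empty set gives $\theta^{-|I|}\ge\theta^{-|I|}\mu(I,\alpha)\ge\theta^{-m}$. So $P$ is nonempty and $|I|\le m$. Now let $J$ be disjoint from $I$ and let $\gamma\in\Omega_J$. Choose a closed set $I'\supseteq I\cup J$ with $|I'|\le|I|+4|J|$. By maximality, every $\alpha'\in\Omega_{I'}$ satisfies
\[
\mu(I',\alpha')\le\theta^{4|J|}\mu(I,\alpha)=n^{|J|}\mu(I,\alpha).
\]
Averaging over the $\alpha'$ that extend $(\alpha,\gamma)$ gives the same bound for $\mu(I\cup J,(\alpha,\gamma))$. This proves~\eqref{eq:dense}, because
\[
\Pr_{x\in P}[x_J=\gamma]=\frac{\mu(I\cup J,(\alpha,\gamma))}{|\Omega_J|\,\mu(I,\alpha)} .
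\]
Finally, a nonempty $I$ has value at most $1/\theta<1/2$. So if $X$ has density at least $1/2$, then the first choice is $I=\emptyset$ and $P=X$.\qed

\subsection{Proof of Lemma~\ref{lem:hitting}}

We use the second moment method on $h$ disjoint groups of cells. Let $y$ be a uniformly random total assignment. Independently, give each cell a uniformly random colour in $[h]$. For a partial assignment $\tau$, put $w(\tau)=\prod_{c\in\dom\tau}h|\Sigma_c|$. For a colour $g$, let $\mathbf 1_g(\tau)$ indicate that $y$ extends $\tau$ and all cells of $\tau$ have colour $g$. This event has probability $1/w(\tau)$. Define
\[
Z_g=\Ex_\rho\bigl[w(\rho)\mathbf 1_g(\rho)\bigr],
\]
a function of $y$ and the colouring with $\Ex Z_g=1$.

The expectation of $w(\tau)w(\tau')\mathbf 1_g(\tau)\mathbf 1_g(\tau')$ is $w(\tau\cap\tau')$ if $\tau$ and $\tau'$ are consistent, and $0$ otherwise. So, with $\rho'$ an independent copy of $\rho$,
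\[
\Ex Z_g^2\le\Ex_{\rho,\rho'}\,w(\rho\cap\rho')\le\Ex_\rho\sum_{\tau\subseteq\rho}w(\tau)\Pr[\tau\subseteq\rho']\le(1+h\eta)^d\le e^{1/2}<2 .
\]
By the Cauchy--Schwarz inequality, $\Pr[Z_g>0]\ge1/2$. We can therefore fix a colouring for which $\sum_g\Pr_y[Z_g>0]\ge h/2$. For this colouring the variables $Z_g$ depend on disjoint sets of cells, so they are independent. They all vanish with probability at most $e^{-h/2}$. If one of them is positive, then $y$ extends a possible value of $\rho$.\qed

\section{Application: Separating Cutting Planes Systems by Length}\label{sec:cp}

We now prove a more precise version of Theorem~\ref{th:cp-intro}. Let $G_n$ be the graphs of Theorem~\ref{th:ptc}.

\begin{theorem}\label{th:cp}
There is $\varepsilon>0$ such that the following holds for all large enough $n$ in the family. The formula $F_{G_n}$ has $N=O(n^{20})$ clauses and a CP refutation of length $O(N)$ with coefficients of magnitude $2^{O(n)}$. Every semantic refutation of it with coefficients of magnitude at most $2^{\varepsilon n}$ has length at least $2^{\varepsilon n}$. Every \cpstar{} refutation of it has length $2^{\Omega(n)}=2^{\Omega(N^{1/20})}$.
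\end{theorem}

\subsection{Length Lower Bounds for Low-Weight Refutations}

Theorem~\ref{th:lifting} applies to $G_n$ with $m=\Omega(n/\log n)$. So there is a constant $c>0$ such that, for large $n$,
\begin{equation}\label{eq:hard}
\text{every rectangle-dag for }\Search(F_{G_n})\text{ has size at least }2^{cn}.
\end{equation}
The formula has $O(n^8)$ variables. By Lemma~\ref{lem:cp-to-dag}, a semantic refutation of length $L$ with coefficients of magnitude at most $W$ must satisfy
\[
L\cdot W^3=\Omega(2^{cn}/n^{24}).
\]
This gives the first lower bound in Theorem~\ref{th:cp} with $\varepsilon=c/5$. Substituting $W=(nL)^{O(1)}$ gives the second.

\subsection{Length Upper Bounds for High-Weight Refutations}

The upper bound holds for every graph.

\begin{theorem}\label{th:upper}
For every DAG $G$ on $n\ge2$ vertices, the formula $F_G$ has a CP refutation of length $O(N)$ with coefficients of magnitude $2^{O(n)}$, where $N$ is the number of clauses. The refutation can be computed from $G$ in polynomial time.
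\end{theorem}

Call a form $E$ \emph{certified} once $E\ge0$ has been derived. The zero form and the form of any constant-width clause can be certified in $O(1)$ steps, and so can the sum of two certified forms. We use two elementary derivations.
\begin{description}
\item[Rounding.] Let $E_1,E_2$ be certified and let $c_1,c_2$ be positive integers. From $c_1E_1+c_2E_2\ge1$ we derive $E_1+E_2\ge1$. To do so, put $c=\max(c_1,c_2)$, add $(c-c_i)E_i\ge0$ for $i=1,2$, and divide by $c$.
\item[Case analysis.] Let $q$ be a selector with range $[K]$ and let $E$ be any form. From the inequalities $E+\form{\sel{q}{j}}\ge1$, $j\in[K]$, we derive $E\ge1$ in $O(K)$ steps. By~\eqref{eq:telescope} their sum is $KE\ge1$, and we divide by $K$.
\end{description}

For $v\in V$, $p\in[R]$ and $k\in[n]$, define
\begin{align*}
Q_{v,p}&=\form{\sel{\pi_v}{p}}, &
\delta_{v,p,k}&=y_{v,p,k}-a_{v,k},\\
H_{v,p,k}&=Q_{v,p}+1-\delta_{v,p,k}, &
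D_{v,p}&=\sum_{k=1}^n2^{n-k}(\delta_{v,p,k}+Q_{v,p}),
\end{align*}
and put $E_{v,p}=D_{v,p}+Q_{v,p}$. Here $H_{v,p,k}$ is the form of the clause saying that $\pi_v\ne p$ or $\up(v,k)$ fails. When $\pi_v=p$ we have $D_{v,p}=E_{v,p}=b_v-a_v$. So the inequalities $E_{v,p}\ge1$, for $p\in[R]$, together express $a_v<b_v$.

\begin{lemma}[Comparison Lemma]\label{lem:comparison}
CP has the following derivations from $F_G$.
\begin{enumerate}
\item Let $r$ be a rule with target $v$, and let $\mathbf p=(p_u)_{u\in\supp(r)}$. Suppose that $D$ is certified and that $D\ge\delta_{v,p_v,k}$ has been derived for all $k\in[T_r]$. Then $\form{C_{r,\mathbf p}}+D\ge1$ can be derived in $O(Rn)$ steps.
\item For all $v$ and $p$, the inequalities $D_{v,p}\ge0$ and $D_{v,p}\ge\delta_{v,p,k}$, $k\in[n]$, can be derived by one use of Part~1 for each order rule of $v$ and $O(n^2)$ further steps.
\item Let $u\in V$ and let $Z$ be certified. Suppose that $E_{u,p}\ge1$ and $Z+H_{u,p,k}\ge1$ have been derived for all $p$ and $k$. Then $Z\ge1$ can be derived in $O(Rn)$ steps.
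\end{enumerate}
\end{lemma}

We first see how the lemma gives the refutation.

\begin{proof}[Proof of Theorem~\ref{th:upper}]
Apply Part~2 to all $v$ and $p$. This also lets us certify every $E_{v,p}$. We now derive $E_{v,p}\ge1$ for all $p$, taking the vertices $v$ in topological order.

Fix $v$ and $p$. For each step rule $(v,\kappa)$ and each choice of $(p_u)_{u\in\pred(v)}$, Part~1 with $p_v=p$ and $D=D_{v,p}$ gives
\[
E_{v,p}+\sum_{u\in\pred(v)}H_{u,p_u,\kappa(u)}\ge1 .
\]
If $v$ is a source we are done. If $v$ has one predecessor, apply Part~3 to it with $Z=E_{v,p}$. If $v$ has two predecessors $u$ and $u'$, first apply Part~3 to $u$ with $Z=E_{v,p}+H_{u',p',k'}$, for each $p'$ and $k'$. Then apply Part~3 to $u'$ with $Z=E_{v,p}$.

Finally, Part~1 applied to the sink rules with $D=0$ gives $H_{z,p,k}\ge1$ for all $p$ and $k$. Part~3 with $u=z$ and $Z=0$ then yields $0\ge1$.

Part~1 is used once for each pair $(r,\mathbf p)$, and at least $Rn$ clauses belong to that pair, so these uses take $O(N)$ steps in all. Each use of Part~3 consumes $Rn$ inequalities $Z+H_{u,p,k}\ge1$ that were derived for it alone, so these uses also take $O(N)$ steps. The further steps in Part~2 number $O(n^3R)=O(N)$. All the forms we have named have coefficients of magnitude $O(2^n)$. The derivations in the lemma add up polynomially many of them with multipliers at most $2^{n+1}$, so every coefficient has magnitude $2^{O(n)}$. The construction plainly runs in polynomial time.
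\end{proof}

\begin{proof}[Proof of the Comparison Lemma]
\emph{Part 1.} Fix $p'\in[R]$ and $k\in[n]$, and let
\[
\Gamma=\form{C_{r,\mathbf p}}+\form{\sel{\pi_r}{p'}}+\form{\sel{y_{r,p'}}{k}} .
\]
If $k>T_r$, then $\Gamma\ge1$ is an axiom, and adding $D\ge0$ gives $\Gamma+D\ge1$. If $k\le T_r$, then the two axioms for $(r,\mathbf p,p',k)$ add up to $2\Gamma+\delta_{v,p_v,k}\ge1$. Adding $D-\delta_{v,p_v,k}\ge0$ and rounding again gives $\Gamma+D\ge1$. Now apply case analysis to the selector $y_{r,p'}$ for each $p'$, and then to the selector $\pi_r$.

\smallskip
\emph{Part 2.} We drop the subscripts $v,p$. Let $D^{(0)}=0$ and $D^{(j)}=2D^{(j-1)}+\delta_j+Q$, so that $D^{(n)}=D_{v,p}$. By induction on $j$ we derive $D^{(j)}\ge0$, and $D^{(j)}\ge\delta_k$ for all $k\in[j]$.

The order rule $r$ with premise $\down(v,j)$ has bound $j-1$ and $\form{C_{r,p}}=Q+1+\delta_j$. So Part~1 applies with $D=D^{(j-1)}$, and gives $D^{(j-1)}+\delta_j+Q\ge0$. This is the inequality $D^{(j)}\ge D^{(j-1)}$. Adding it to the inequalities for $j-1$ gives $D^{(j)}\ge0$, and $D^{(j)}\ge\delta_k$ for $k<j$. The remaining inequality $D^{(j)}\ge\delta_j$ is $2D^{(j-1)}+Q\ge0$, a combination of certified forms.

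\smallskip
\emph{Part 3.} Fix $p$ and drop the subscripts $u,p$. The hypothesis for $k$ can be written as $Z+2Q-(\delta_k+Q)\ge0$. Multiplying it by $2^{n-k}$ and summing over $k$ gives
\[
(2^n-1)(Z+2Q)-D_{u,p}\ge0 .
\]
Adding $E_{u,p}=D_{u,p}+Q\ge1$ cancels $D_{u,p}$ and leaves
\[
(2^n-1)Z+(2^{n+1}-1)Q\ge1 .
\]
Rounding gives $Z+Q_{u,p}\ge1$. Having done this for every $p$, we obtain $Z\ge1$ by case analysis on $\pi_u$.
\end{proof}

This completes the proof of Theorem~\ref{th:cp}.

\section{Application: Separating Monotone Boolean and Real Circuits}\label{sec:circuits}

We turn to Theorem~\ref{th:circuit-intro}. In both circuit models the gates have fan-in at most $2$, and the size is the number of nodes.

We attach a function to the formula as in~\cite{HP17,FPPR17}. Let $C_1,\dots,C_N$ be the clauses of $F_{G_n}$. Write $C_j=C_j^A\vee C_j^B$, where the two parts contain Alice's and Bob's variables respectively. For $x\in\cX$ and $y\in\cY$, define $w^x,w^y\in\{0,1\}^N$ by
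\[
w^x_j=1\iff x\text{ falsifies }C^A_j,\qquad\qquad w^y_j=1\iff y\text{ satisfies }C^B_j .
\]
A function $f\colon\{0,1\}^N\to\{0,1\}$ is \emph{separating} if $f(w^x)=1$ for all $x\in\cX$ and $f(w^y)=0$ for all $y\in\cY$. Since $n=\Omega(N^{1/20})$, Theorem~\ref{th:circuit-intro} follows from the next two lemmas.

\begin{lemma}
Every monotone Boolean circuit that computes a separating function has size $2^{\Omega(n)}$.
\end{lemma}

\begin{proof}
We use the standard translation of circuits into rectangle-dags~\cite{Raz95,Sok17}. To each node $g$ of the circuit assign the rectangle $\{x:g(w^x)=1\}\times\{y:g(w^y)=0\}$. The output gets $\cX\times\cY$. The rectangle of an AND or OR gate is covered by those of its two inputs. Every pair in the rectangle of the input $w_j$ falsifies $C_j$, and the rectangle of a constant is empty. So we have a rectangle-dag for $\Search(F_{G_n})$, and~\eqref{eq:hard} applies.
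\end{proof}

\begin{lemma}
There is a separating function $f_n$ that has a monotone real circuit of size $O(N)$. Given $n$ and $w$, the value $f_n(w)$ can be computed in time polynomial in $N$.
\end{lemma}

\begin{proof}
We apply Pudlák's interpolation~\cite{Pud97} to the refutation of Theorem~\ref{th:upper}, keeping track of the size of the numbers. Write a line as $\alpha(x)+\beta(y)\ge c$, with $\alpha$ and $\beta$ homogeneous. We assign to it an integer-valued gate $g$ such that
\begin{equation}\label{eq:interp}
g(w^x)\ge c-\alpha(x)\quad\text{and}\quad g(w^y)\le\beta(y)\qquad\text{for all }x\in\cX,\ y\in\cY .
\end{equation}
\begin{itemize}
\item For the axiom $C_j$, let $g=w_j-e$, where $e$ is the number of negated variables in $C^B_j$. Then~\eqref{eq:interp} restates the inequalities $w^x_j\ge1-\form{C^A_j}(x)$ and $w^y_j\le\form{C^B_j}(y)$.
\item For a Boolean axiom, let $g=0$ if the variable is Alice's, and $g=c$ if it is Bob's.
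\item For a linear combination of two lines, take the same combination of their gates.
\item For a division by $d$ of a line with gate $g'$, let $g=\lceil g'/d\rceil$. Here~\eqref{eq:interp} is preserved because $\alpha(x)$ and $\beta(y)$ are integers.
\end{itemize}
Let $\Lambda=2^{O(n)}$ be an integer that bounds $|c-\alpha(x)|$ and $|\beta(y)|$ over all lines and inputs; such a bound can be read off the coefficients. Truncate the output of every gate to the interval $[-\Lambda,\Lambda]$. This preserves~\eqref{eq:interp}, and each gate is still a non-decreasing function of at most two arguments.

The gate $g$ of the last line satisfies $g(w^x)\ge1$ and $g(w^y)\le0$. Let $f_n(w)=1$ if and only if $g(w)\ge1$. Then $f_n$ is monotone and separating, and its circuit has size $O(N)$. The circuit can be built in polynomial time. It can also be evaluated in polynomial time, since all gate values are integers with $O(n)$ bits.
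\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that large coefficients can shorten cutting planes refutations exponentially, and that real gates can shrink monotone circuits exponentially for a function in polynomial time. Both results rest on one difference between rectangles and halfspaces: a small family of rectangles cannot prevent Bob from increasing a long integer.

Several questions remain. Our short refutations keep polynomially many inequalities in memory. Are there formulas with CP refutations of polynomial length \emph{and} constant line space, as in~\cite{dRMNPRV20}, that require superpolynomial length in \cpstar{}? Next, we have not optimized the exponent $1/20$, most of which is due to the four pointers in the clauses of a step rule. How close to $2^{\Omega(N)}$ can an explicit separation get? Finally, it would be useful to have a version of Theorem~\ref{th:lifting-intro} for arbitrary outer formulas. It would need a width measure in which the adversary may revise some of its earlier answers.

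\appendix

\section{A Matching Upper Bound for Rectangle-Dags}\label{app:upper}

We show that $F_G$ has a resolution refutation, with weakening, of length $n^{O(\Peb(G))}$. Read as inequalities, its clauses form a semantic refutation with coefficients of magnitude at most $1$. Lemma~\ref{lem:cp-to-dag} then gives the upper bound in Theorem~\ref{th:lifting-intro}.

Resolution can eliminate a selector $q$: from the clauses $C\vee\sel{q}{j}$ for all $j$, it derives $C$ by resolving on $q_1,q_2,\dots$ in turn. Let $\emptyset=S_0,\dots,S_\ell$ be an optimal pebbling with $z\in S_\ell$ in which no configuration repeats, so that $\ell\le(n+1)^{\Peb(G)}$. For $j=\ell,\dots,0$ and every choice $\phi=(p_v,k_v)_{v\in S_j}$ of pairs in $[R]\times[n]$, we derive
\[
K_{j,\phi}=\bigvee_{v\in S_j}\bigl(\sel{\pi_v}{p_v}\vee a_{v,k_v}\vee\neg y_{v,p_v,k_v}\bigr).
\]
For $j=0$ this is the empty clause.

For $j=\ell$, take the clauses of the sink rule $r$ with premise $\up(z,k_z)$ and the choice $p_z$. Eliminate the selectors $y_{r,p'}$ and $\pi_r$, and weaken. If $S_{j+1}\subseteq S_j$, then $K_{j,\phi}$ is a weakening of a clause for $j+1$.

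Otherwise $S_{j+1}=S_j\cup\{v\}$ with $\pred(v)\subseteq S_j$. Let $r$ be the step rule for $v$ with $\kappa(u)=k_u$. For all $p$ and $k$ we have already derived $K_{j,\phi}\vee\sel{\pi_v}{p}\vee a_{v,k}\vee\neg y_{v,p,k}$. For each $p'$, resolve this clause with the two clauses of $r$ for $p'$, $k$, $p_v=p$, and the $p_u$ given by $\phi$. The result is
\[
K_{j,\phi}\vee\sel{\pi_v}{p}\vee\sel{\pi_r}{p'}\vee\sel{y_{r,p'}}{k}.
\]
Eliminating the selectors $y_{r,p'}$, $\pi_r$ and $\pi_v$, in this order, gives $K_{j,\phi}$.

There are at most $(\ell+1)(Rn)^{\Peb(G)}$ clauses $K_{j,\phi}$, and each takes $n^{O(1)}$ steps. The total length is $n^{O(\Peb(G))}$.

\end{document}
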